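\documentclass[11pt]{amsart}
\usepackage{amssymb}

\title{Isomorphisms of corona algebras, and Morita equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\OCA}{\mathrm{OCA}}
\newcommand{\MA}{\mathrm{MA}_{\aleph_1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Pic}{Pic}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}

\begin{document}

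\begin{abstract}
  In 1971 Sakai asked whether a separable simple C*-algebra can be
  recovered from its corona.  We solve this problem under forcing
  axioms.  Specifically, $\OCA$ and $\MA$ imply that every isomorphism
  between the coronas of two separable, simple, non-unital C*-algebras
  is induced by a Morita equivalence, so that the algebras are stably
  isomorphic.  No nuclearity, regularity or $K$-theoretic assumption
  is made.  We also establish a connection with perturbation theory.
  For arbitrary separable C*-algebras, an isomorphism of coronas has a
  Borel graph if and only if it is implemented by an operator which
  makes the Kadison--Kastler distance between the two algebras vanish
  at infinity.
\end{abstract}

\maketitle

\section{Introduction}

The problem of recovering a C*-algebra from its corona goes back to
Sakai \cite{Sak}, who asked whether separable simple C*-algebras with
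isomorphic coronas are isomorphic.  Elliott \cite{Ell} obtained the
first results, for matroid algebras, and Brown \cite{Br:M} later showed
that a separable algebra is determined by its multiplier algebra.  For
coronas the general problem has remained open, even as a question of
relative consistency (see the survey \cite{FGVV}).  In this paper we
solve it under forcing axioms.

For a non-unital C*-algebra $A$ we write $M(A)$ for the multiplier
algebra, $Q(A)=M(A)/A$ for the corona, and $\dot x$ for the image of
$x\in M(A)$ in $Q(A)$.  Sakai's question needs a correction, since $A$
and $(1-p)A(1-p)$ have the same corona for every projection $p\in A$.
For instance, this relates the two non-isomorphic AF algebras with
dimension group $\mathbb Z[1/2]$ and scales $[0,1)$ and $[0,3/4)$.  The
following notion allows for such changes.

\begin{definition}
  A \emph{Fredholm equivalence} from $A$ to $B$ is a pair $(X,T)$,
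  where $X$ is a $B$--$A$ imprimitivity bimodule and $T$ is a
  multiplier of $X$ (an adjointable operator from the right Hilbert
  module $A$ to $X$) such that $1-T^*T\in A$ and $1-TT^*\in B$.
\end{definition}

The map $x\mapsto TxT^*$ then induces an isomorphism from $Q(A)$ onto
$Q(B)$.  Inner automorphisms arise in this way, as do the isomorphisms
coming from cutting by $1-p$.  Fredholm equivalent separable algebras
are Morita equivalent, and hence stably isomorphic \cite{BGR}.

One cannot prove in ZFC that every isomorphism has this form.  Under
the Continuum Hypothesis there are too many automorphisms, as shown by
Phillips and Weaver \cite{PW} for the Calkin algebra and by Coskey and
Farah \cite{CF} for the corona of every separable simple non-unital
algebra.  The latter authors proposed the following dividing line.

\begin{definition}
  Let $A$ and $B$ be separable.  An isomorphism $\Phi\colon Q(A)\to
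  Q(B)$ is \emph{trivial} if the pairs of contractions in
  \[
  \Gamma_\Phi=\{(x,y)\in M(A)\times M(B):\Phi(\dot x)=\dot y\}
  \]
  form a Borel set in the product of the strict topologies.
\end{definition}

They conjectured that forcing axioms leave only trivial automorphisms,
and Vignati confirmed this.  Here $\OCA$ is Todorcevic's Open Coloring
Axiom and $\MA$ is Martin's Axiom at $\aleph_1$; their conjunction is
consistent relative to ZFC.

\begin{theorem}[{Vignati \cite[Theorem~B]{Vi}}]
  \label{thm:vignati}
  Assume $\OCA$ and $\MA$.  Then every isomorphism between coronas of
  separable C*-algebras is trivial.
\end{theorem}

On its face, a Borel graph gives no relation between $A$ and $B$.  An
algebraic description of trivial isomorphisms was requested in
\cite[\S7]{CF}.  Vignati proposed one in \cite{Vi}, but Alekseev, Farah
and Thom \cite{AFT} showed that it fails for certain direct sums of
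unital algebras.  Our main theorem says that unital quotients are the
only obstruction.

\begin{theorem}
  \label{thm:main}
  Assume $\OCA$ and $\MA$.  Let $A$ and $B$ be separable C*-algebras
  with no nonzero unital quotients; for example, let them be simple and
  non-unital.  Then every isomorphism from $Q(A)$ onto $Q(B)$ is
  induced by a Fredholm equivalence.  In particular, $Q(A)\cong Q(B)$
  if and only if $A$ and $B$ are Fredholm equivalent, and in that case
  $A\otimes\cK\cong B\otimes\cK$.
\end{theorem}

The bimodule is unique, and this computes the outer automorphism group.
Recall that the Picard group $\Pic(A)$ consists of the isomorphism
classes of $A$--$A$ imprimitivity bimodules.

\begin{corollary}
  \label{cor:out}
  Assume $\OCA$ and $\MA$, and let $A$ be as above.  Then the outer
  automorphism group of $Q(A)$ is isomorphic to the subgroup of
  $\Pic(A)$ formed by the bimodules that occur in Fredholm
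  equivalences.
\end{corollary}

We also describe the trivial isomorphisms for all separable algebras.
Suppose that $A\subset\cB(H)$ and $B\subset\cB(K)$ act nondegenerately.
Call an operator from $H$ to $K$ \emph{negligible} if it lies in the
closed span of $B\,\cB(H,K)A$.  The same term applies to operators on
$H$ or on $K$, using one algebra on both sides.

\begin{definition}
  An operator $U\colon H\to K$ is a \emph{conjugacy at infinity} if
  \begin{itemize}
  \item $U^*U-1$, $UU^*-1$, and all elements of $UA$ and $BU$ are
    negligible; and
  \item $\dist(Ua_kU^*,B)\to0$ and $\dist(U^*b_kU,A)\to0$ whenever
    $(a_k)$ and $(b_k)$ are bounded sequences in $A$ and $B$ that
    converge strictly to $0$.
  \end{itemize}
\end{definition}

Conjugation by such a $U$ induces an isomorphism of the coronas
(Proposition~\ref{P.induced}).  We call an isomorphism \emph{spatial}
if it arises in this way from some pair of faithful representations.

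\begin{theorem}
  \label{thm:spatial}
  An isomorphism between coronas of separable non-unital C*-algebras is
  trivial if and only if it is spatial.  Hence $\OCA$ and $\MA$ imply
  that two such algebras have isomorphic coronas if and only if they
  are conjugate at infinity.
\end{theorem}

Let us compare these results with earlier ones.  For $A=B=\cK$,
Theorem~\ref{thm:main} is Farah's theorem that all automorphisms of the
Calkin algebra are inner \cite{Fa:All}.  Under the same axioms the
Calkin algebra is not the corona of any other separable simple algebra
(see \cite[\S6]{Fa:T}).  Vignati \cite{Vi} obtained an algebraic
description in the abelian case.  Further results in
\cite{MV,Vi,AFT} concern algebras assembled from unital pieces in
special classes, such as the AF or the classifiable algebras.  They rest
on Ulam stability, the possibility of correcting an approximate
isomorphism to an exact one.  This is tied to the Kadison--Kastler
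problem \cite{Vi}, and it is not available in general
\cite{Jo,AFT,OA:close}.

Our proof never corrects a single approximate isomorphism.  In
Section~\ref{S.Germ} we use Baire category to extract from a trivial
isomorphism one nonlinear function $A\to B$ that becomes an isomorphism
at infinity.  In Section~\ref{S.Spatial} we linearize it in each
irreducible representation and prove Theorem~\ref{thm:spatial}.  In
Section~\ref{S.Main} we observe that, in the absence of unital
quotients, every neighborhood of infinity in $A$ is Morita equivalent to
$A$ itself.  Each neighborhood therefore gives an approximate Morita
equivalence between $A$ and $B$.  These form a Cauchy sequence, whose
limit is the required bimodule.  Uniqueness is proved in
Section~\ref{S.Unique}, and the hypothesis used in these two sections is
verified in Section~\ref{S.Algebras}.  Section~\ref{S.Trivial} relates
our description to Vignati's.

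Two points about the scope of the results should be noted.  First,
forcing axioms enter only through Theorem~\ref{thm:vignati}, and we do
not know whether the stable isomorphism in Theorem~\ref{thm:main} can be
obtained in ZFC.  Second, Theorem~\ref{thm:main} and its corollary use,
in their full generality, the solution of Kadison's similarity problem
in the recent preprint \cite{OA:sim}.  The statement we need is
Theorem~\ref{thm:sim}.  It is not needed for nuclear algebras, nor for
Theorem~\ref{thm:spatial}.

\section{Sequences escaping to infinity}
\label{S.Germ}

We begin by showing that a trivial isomorphism is governed by a single
function from $A$ to $B$.  Throughout, $A$ and $B$ are separable and
non-unital, and $\Phi\colon Q(A)\to Q(B)$ is an isomorphism.

Fix an approximate unit $(e_n)$ of positive contractions in $A$ with
$e_{n+1}e_n=e_n$, and a similar one $(f_n)$ in $B$.  For $m<n$ let
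\[
A_m=\{a\in A:e_ma=ae_m=0\},\qquad A[m,n]=\{a\in A_m:e_na=ae_n=a\},
\]
and define $B_m$ likewise.  The \emph{tails} $A_m$ form a decreasing
sequence of hereditary subalgebras.  The tail $A_m$ contains
$(1-e_{m+1})A(1-e_{m+1})$, and $\bigcup_nA[m,n]$ is dense in it.  A
bounded sequence $(a_k)$ in $A$ \emph{escapes} if it converges strictly
to $0$, or equivalently, if $\dist(a_k,A_m)\to0$ for every $m$.

\begin{lemma}
  \label{L.sparse}
  Given finitely many escaping sequences in $A$, every infinite subset
  of $\NN$ has an infinite subset $S$ with the following property.  Let
  $R\subset S$ be infinite, and let $(a_k)$ and $(a_k')$ be among the
  sequences.  Then $\sum_{k\in R}a_k$ converges strictly with bounded
  partial sums, its image in $Q(A)$ has norm
  $\limsup_{k\in R}\norm{a_k}$, and its product with
  $\sum_{k\in R}a_k'$ equals $\sum_{k\in R}a_ka_k'$ modulo $A$.
\end{lemma}

\begin{proof}
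  Choose $S$ and integers $m_k<n_k$, with $n_k\leq m_l$ for $k<l$ in
  $S$, so that the distances from the $k$th terms to $A[m_k,n_k]$ are
  summable over $S$.  Summable errors do not affect the assertions, so
  we may assume that the $k$th terms lie in $A[m_k,n_k]$.  These
  algebras are mutually orthogonal, and multiplication by $1-e_{n_k}$
  deletes the terms up to the $k$th and fixes the others.  The
  assertions follow.
\end{proof}

\begin{definition}
  Escaping sequences $(a_k)$ in $A$ and $(b_k)$ in $B$ are
  \emph{matched} if every infinite subset of $\NN$ has an infinite
  subset $S$ such that, for all $R\subset S$, the series
  $\sum_{k\in R}a_k$ and $\sum_{k\in R}b_k$ converge strictly to a pair
  in $\Gamma_\Phi$.
\end{definition}

\begin{lemma}
  \label{L.match}
  The matched pairs form a $*$-algebra under termwise operations.  It
  is closed under perturbations that tend to $0$ in norm, under
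  multiplication by bounded scalar sequences, and under multiplication
  on either side by a fixed element of $\Gamma_\Phi$.  If $(a_k)$ and
  $(b_k)$ are matched, then $\norm{a_k}-\norm{b_k}\to0$.
\end{lemma}

\begin{proof}
  We may always shrink $S$.  Thus we may assume that
  Lemma~\ref{L.sparse} applies to all sequences involved, that a given
  perturbation is summable, and that a given bounded scalar sequence
  converges with summable errors.  The closure properties now hold
  because $\Gamma_\Phi$ is a $*$-algebra containing $A\oplus B$.  For
  the last assertion, shrink $S$ so that both norms converge, and use
  that $\Phi$ is isometric.
\end{proof}

Here is the main result of this section.  Its proof is a version of the
method of stabilizers from \cite{Ve,Fa:All}.  The liftings in
\cite{MV,Vi} are attached to a chosen sequence of blocks, whereas we
need one function that serves all sequences at once.

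\begin{theorem}
  \label{thm:germ}
  If $\Phi$ is trivial, then there is a positively homogeneous function
  $\varphi\colon A\to B$ with $\norm{\varphi(a)}\leq2\norm a$ such that
  every escaping sequence $(a_k)$ is matched with $(\varphi(a_k))$.
\end{theorem}

\begin{proof}
  For $m<n$ fix a countable dense subset $D[m,n]$ of the unit ball of
  $A[m,n]$ that contains $0$.  A \emph{block} is a triple $a=(m,n,d)$
  with $d\in D[m,n]$.  It starts at $m$ and ends at $n$.  We write
  $a^0=(m,n,0)$, and in sums we identify $a$ with $d$.  A \emph{word} is
  a sequence of blocks, each starting no earlier than its predecessor
  ends.  The infinite words form a Polish space $Z$, whose basic open
  sets $[p]$ are determined by finite words $p$.  Taking the sum of a
  word is a strictly continuous map $\Sigma$ from $Z$ into the unit
  ball of $M(A)$.

  By the Jankov--von Neumann theorem \cite[Theorem~18.1]{Ke} there is a
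  Baire measurable map $F$ from $Z$ into the unit ball of $M(B)$ such
  that $(\Sigma z,F(z))\in\Gamma_\Phi$ for all $z$.  If $a$ is a block
  that can follow the finite word $q$, and $z\in Z$ can follow $a$, let
  \[
  g_{q,a}(z)=F(qaz)-F(qa^0z).
  \]
  This is an element of $B$ of norm at most $2$.  Since $B$ is
  separable and its closed balls are strictly closed, $g_{q,a}$ is
  Baire measurable for the norm topology.  So there is a dense
  $G_\delta$ set $G\subset Z$ on which $F$ is strictly continuous and
  each $g_{q,a}$ is norm continuous where defined.  We may assume that
  $G$ is closed under deleting finite initial segments.  Write
  $G=\bigcap_kG_k$ with $G_k$ open.  Choose $z_{q,a}\in G$ that can
  follow $a$, and let
  \[
  \varphi_q(a)=g_{q,a}(z_{q,a}).
  \]

  Consider the following game, which starts from the empty position
  $p_0$.  In round $k$, player~I chooses a finite word $q_k$ extending
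  $p_k$ and a block $a_k$ that can follow $q_k$.  Player~II chooses a
  finite word $r_k$ that can follow $a_k$, and the new position is
  $p_{k+1}=q_ka_k^0r_k$.

  \smallskip\noindent\emph{Claim 1.}  Player~II can ensure that for
  every $R\subset\NN$ the series $\sum_{k\in R}a_k$ and
  $\sum_{k\in R}\varphi_{q_k}(a_k)$ converge strictly to a pair in
  $\Gamma_\Phi$.
  \smallskip

  She chooses $r_k$ so that
  \begin{itemize}
  \item $\norm{g_{q_k,a_k}(z)-\varphi_{q_k}(a_k)}<2^{-k}$ for all
    $z\in G\cap[r_k]$; and
  \item $[p]\subset G_k$ for each of the words $p$ obtained from
    $p_{k+1}$ by restoring some of the blocks $a_0,\dots,a_k$ in place
    of $a_0^0,\dots,a_k^0$.
  \end{itemize}
  The first condition holds for a long initial segment of
  $z_{q_k,a_k}$, and finitely many further extensions secure the second.
  For $R\subset\NN$ let $z_R$ be the word $\bigcup_kp_k$ with the blocks
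  $a_k$, $k\in R$, restored.  Then $z_R\in G$.  With
  $R_k=\{j\in R:j\geq k\}$ we have $z_{R_k}\to z_\emptyset$, so
  \[
  F(z_R)-F(z_\emptyset)=\sum_{k\in R}\bigl(F(z_{R_k})-F(z_{R_{k+1}})\bigr)
  \]
  strictly.  The $k$th term is $g_{q_k,a_k}(z)$ for some
  $z\in G\cap[r_k]$, so it is within $2^{-k}$ of $\varphi_{q_k}(a_k)$.
  Since $\Sigma z_R-\Sigma z_\emptyset=\sum_{k\in R}a_k$, the claim
  follows.

  It remains to remove the dependence on $q$.  For functions
  $\lambda,\mu$ from the blocks to the ball of radius $2$ in $B$, let
  $d_\infty(\lambda,\mu)$ be the upper limit of
  $\norm{\lambda(a)-\mu(a)}$ as the start of $a$ tends to infinity.
  This is a complete pseudometric.  We extend each $\varphi_q$ by zero
  to all blocks.

  \smallskip\noindent\emph{Claim 2.}  For all $\epsilon>0$, any finite
  words $p,p'$ have extensions $r,r'$ such that
  $d_\infty(\varphi_q,\varphi_{q'})\leq\epsilon$ whenever $q$ extends
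  $r$ and $q'$ extends $r'$.
  \smallskip

  Otherwise, run two plays in which II follows her strategy.  In each
  round I can extend the two positions to $q_k\supset p$ and
  $q_k'\supset p'$ with
  $d_\infty(\varphi_{q_k},\varphi_{q_k'})>\epsilon$.  He then plays the
  same block $a_k$ in both, chosen so that
  $\|\varphi_{q_k}(a_k)-\varphi_{q'_k}(a_k)\|>\epsilon$.  By Claim~1
  both resulting sequences in $B$ are matched with $(a_k)$.  This
  contradicts Lemma~\ref{L.match}.

  By Claim~2 there are words $s_0\subset s_1\subset\cdots$ such that
  $\{\varphi_q:q\supset s_j\}$ has diameter at most $2^{-j}$.  Let
  $\lambda$ be a $d_\infty$-limit of the $\varphi_{s_j}$.  Applying
  Claim~2 to $s_j$ and an arbitrary $p'$, we see that every finite word
  has extensions $q$ with $d_\infty(\varphi_q,\lambda)$ arbitrarily
  small.  Now let $(a_k)$ be blocks whose starts tend to infinity.
  Inside any infinite set of indices, I can play a subsequence
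  $(a_{k_j})$ so that
  $\|\varphi_{q_j}(a_{k_j})-\lambda(a_{k_j})\|<2^{-j}$.  Hence $(a_k)$
  and $(\lambda(a_k))$ are matched.

  Finally, for $a\in A$ of norm one choose a block $(m,n,d)$ with
  $\norm{a-d}<2/(m+1)$ and $m$ as large as possible.  This makes sense
  because $\dist(a,A_m)\to1$.  Let $\varphi(a)=\lambda(m,n,d)$, and
  extend $\varphi$ by positive homogeneity.  Along an escaping sequence
  of norm-one elements we have $m\to\infty$, so the conclusion holds for
  such sequences.  The general case follows from Lemma~\ref{L.match} by
  passing to subsequences on which the norms converge.
\end{proof}

Assume from now on that $\Phi$ is trivial.  Fix $\varphi$ as above, and
let $\psi\colon B\to A$ be the corresponding function for $\Phi^{-1}$.
By Lemma~\ref{L.match}, a sequence determines its match up to a
norm-null sequence.  Hence for escaping sequences and
$(x,y)\in\Gamma_\Phi$ we have
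\begin{equation}
  \label{e.inverse}
  \varphi(\psi(b_k))-b_k\to0,\qquad \varphi(xa_k)-y\varphi(a_k)\to0 .
\end{equation}

We will also need a uniform version.  In statements about the $n$th
tail, $s\approx t$ means $\norm{s-t}\leq\epsilon_n$ for a sequence
$\epsilon_n$ decreasing to $0$.  This sequence may change from line to
line, but it never depends on the elements or representations under
discussion.  An element is called \emph{bounded} if its norm is at most
an absolute constant.

\begin{lemma}
  \label{L.uniform}
  Let $a,a'\in A_n$, $b\in B$ and $t\in\mathbb C$ be bounded.
  \begin{enumerate}
  \item We have $\varphi(a+ta')\approx\varphi(a)+t\varphi(a')$,
    $\varphi(aa')\approx\varphi(a)\varphi(a')$,
    $\varphi(a^*)\approx\varphi(a)^*$, and
    $\norm{\varphi(a)}\approx\norm a$.
  \item There is a bounded $c\in A_n$ with
    $\varphi(a)b\varphi(a')\approx\varphi(c)$.
  \end{enumerate}
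\end{lemma}

\begin{proof}
  It suffices to consider bounded sequences $a_k,a_k'\in A_{n_k}$ with
  $n_k\to\infty$, together with bounded $b_k$ and $t_k$.  Then (1)
  follows from Lemma~\ref{L.match}.  For (2), note that
  $y_k=\varphi(a_k)b_k\varphi(a_k')$ escapes.  Choose positive
  contractions $g_k\in A_{n_k}$ with $g_ka_k-a_k\to0$ and
  $a_k'g_k-a_k'\to0$.  Then $c_k=g_k\psi(y_k)g_k$ lies in $A_{n_k}$ and
  is matched with $\varphi(g_k)y_k\varphi(g_k)$, and hence with $y_k$.
  Thus $\varphi(c_k)-y_k\to0$.
\end{proof}

\section{Connection with perturbation theory}
\label{S.Spatial}

In this section we prove Theorem~\ref{thm:spatial}.  We first record
some facts about negligible operators.  An operator $N\colon H\to K$ is
negligible if and only if
$\norm{N(1-e_n)}+\norm{(1-f_n)N}\to0$.  Since $1-e_n$ is the strong
limit of the elements $e_l-e_n$, this happens if and only if $Na_k\to0$
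and $b_kN\to0$ for all escaping sequences.  A multiplier of $A$ is
negligible exactly when it lies in $A$.  If $U$ is a conjugacy at
infinity, then the product of a negligible operator with $U$, with
$U^*$, or with a multiplier is negligible.

\begin{proposition}
  \label{P.induced}
  Let $U$ be a conjugacy at infinity.  The pairs
  $(x,y)\in M(A)\times M(B)$ for which $UxU^*-y$ is negligible form the
  graph of a trivial isomorphism from $Q(A)$ onto $Q(B)$.
\end{proposition}

\begin{proof}
  Let $x\in M(A)$.  Using a quasicentral approximate unit in the convex
  hull of the $e_n$, as in \cite{Arv}, write $x=a+\sum_jx_j$ with
  $a,x_j\in A$.  Here the series converges strictly with partial sums of
  norm at most $\norm x$, and the $x_j$ lie in tails which we may
  prescribe in advance.  So we can arrange that
  $\norm{Ux_jU^*-b_j}<2^{-j}$ for some $b_j\in B$.  Then
  $N=\sum_j(Ux_jU^*-b_j)$ is negligible.  Let $y=U(x-a)U^*-N$.  For
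  $b\in B$ the series $\sum_jbUx_jU^*$ converges in norm, because $bU$
  is negligible.  Hence $by=\sum_jbb_j\in B$, and similarly $yb\in B$.
  Thus $y\in M(B)$ and $UxU^*-y$ is negligible.

  The same argument applies to $U^*$.  Modulo negligible operators, the
  two conjugations are mutually inverse $*$-homomorphisms, so we obtain
  an isomorphism.  A pair $(x,y)$ is in its graph if and only if
  $\norm{(1-f_n)(UxU^*-y)}\to0$.  These norms are strictly lower
  semicontinuous on bounded sets, so the isomorphism is trivial.
\end{proof}

For the converse we must replace $\varphi$ by something linear.  A map
between Hilbert spaces that nearly preserves inner products need not be
near a linear map; the examples come from the twisted sums of Kalton
and Peck \cite{KP}.  The next lemma shows that an equivariance
assumption excludes them.

\begin{lemma}
  \label{L.linear}
  Let $0<\delta<1$ and let $v\colon H\to K$ be a positively homogeneous
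  map between Hilbert spaces such that
  \begin{itemize}
  \item $\abs{\langle v(\xi),v(\eta)\rangle-\langle\xi,\eta\rangle}
    \leq\delta^2\norm\xi\norm\eta$ for all $\xi,\eta$; and
  \item for every unitary $g$ on a finite-dimensional subspace $E$ of
    $H$ there is $T_g\in\cB(K)$ with $\norm{T_g}\leq4$ and
    $\norm{T_gv(\xi)-v(g\xi)}\leq\delta\norm\xi$ for all $\xi\in E$.
  \end{itemize}
  Then there is a linear $u\colon H\to K$ with
  $\norm{u\xi-v(\xi)}\leq C\delta\norm\xi$ for all $\xi$, where $C$ is
  an absolute constant.
\end{lemma}

\begin{proof}
  By weak compactness it suffices to find $u$ on each
  finite-dimensional $E$.  Expanding the square of the norm gives
  \begin{equation}
    \label{e.additive}
    \norm{v(s\xi+t\eta)-sv(\xi)-tv(\eta)}
    \leq2\delta(\abs s\norm\xi+\abs t\norm\eta)
  \end{equation}
  for $s,t\in\mathbb C$.  In particular, $v$ oscillates by $O(\delta)$
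  on subsets of the unit sphere of diameter $\delta$.  Using finite
  nets, we may therefore replace $v$ on the sphere of $E$, and the map
  $g\mapsto T_g$, by Borel functions with finitely many values.  This
  moves $v$ by $O(\delta)$, and it preserves \eqref{e.additive} and the
  second hypothesis with $O(\delta)$ in place of $\delta$.

  Let $\xi,\eta$ be independent, unitarily invariant Gaussian vectors in
  $E$ with $\mathbb E\norm\xi^2=1$.  Let $v=\sum_kv_k$ be the Hermite
  expansion of $v$, so that $v_0$ is constant and $v_1$ is real-linear.
  By Mehler's formula,
  \[
  \mathbb E_\eta\,v\Bigl(\frac{\xi+\eta}{\sqrt2}\Bigr)
  =\sum_k2^{-k/2}v_k(\xi).
  \]
  By \eqref{e.additive} this function is within $O(\delta)$ of
  $(v+v_0)/\sqrt2$ in $L^2$.  For $k\neq1$ the coefficients of $v_k$ in
  the two expressions differ by at least $1/5$.  Hence
  $\norm{v-v_1}_{L^2}=O(\delta)$.  By homogeneity, the same estimate
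  holds for the uniform measure on the unit sphere.

  Now average over the unitary group of $E$, and let
  $L\xi=\int T_{g^{-1}}v_1(g\xi)\,dg$.  For every unit vector $\xi$ the
  vector $g\xi$ is uniformly distributed on the sphere, so
  \[
  \norm{L\xi-v(\xi)}\leq4\int\norm{(v_1-v)(g\xi)}\,dg+O(\delta)=O(\delta).
  \]
  The map $L$ is real-linear, and by \eqref{e.additive} the
  complex-linear map $u\xi=\frac12(L\xi-iL(i\xi))$ is as required.
\end{proof}

Given an irreducible representation $\pi$ of $A$ on $H_\pi$, let $H_n$
be the closure of $\pi(A_n)H_\pi$.  If $H_n\neq0$, then the hereditary
subalgebra $A_n$ acts irreducibly on it.  By Kadison's transitivity
theorem, every contraction from a finite-dimensional subspace of $H_n$
into $H_n$ is then the restriction of $\pi(a)$ for some $a\in A_n$ with
$\norm a\leq2$.

\begin{lemma}
  \label{L.partner}
  Let $n$ be large, and let $\pi$ be irreducible with $H_n\neq0$.  Then
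  there are an irreducible representation $\sigma$ of $B$ on a space
  $K_\sigma$ and a linear operator $u\colon H_n\to K_\sigma$ such that
  \[
  u^*u\approx1,\qquad \sigma(\varphi(a))u\approx u\pi(a)
  \quad\text{for all contractions }a\in A_n .
  \]
\end{lemma}

\begin{proof}
  Fix a unit vector $\xi\in H_n$, and let $\omega$ be the pure state it
  defines on $A_n$.  By excision \cite[Proposition~2.2]{AAP} and
  separability, there is a decreasing sequence of positive contractions
  $h_i\in A_n$ with $\omega(h_i)=1$ and
  $\norm{h_iah_i-\omega(a)h_i^2}\to0$ for all $a\in A_n$.

  Let $b_i$ be the real part of $\varphi(h_i)$.  By
  Lemma~\ref{L.uniform}, $b_l$ is near a positive element of norm one,
  and $b_i-b_l$ is near a positive element for $i\leq l$.  So for each
  $l$ some state of $B$ is at least $1-\epsilon_n$ on all of
  $b_0,\dots,b_l$.  A weak* cluster point of these states is at least
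  $1-\epsilon_n$ on every $b_i$.  By Choquet's theorem it is the
  barycenter of a probability measure on the pure states and $0$.
  Fatou's lemma now gives a pure state $\rho$ of $B$ with
  $\limsup_i\rho(b_i)\geq1-\epsilon_n$.

  Let $(\sigma,K_\sigma,\zeta)$ be the GNS triple of $\rho$.  Then
  $\sigma(\varphi(h_i))\zeta\approx\zeta$ for infinitely many $i$.  For
  bounded $a\in A_n$ and a large such $i$,
  \[
  \rho(\varphi(a))\approx\rho(\varphi(h_iah_i))
  \approx\omega(a)\rho(\varphi(h_i^2))\approx\omega(a).
  \]
  Consequently, for bounded $a,a'\in A_n$,
  \begin{equation}
    \label{e.inner}
    \langle\sigma(\varphi(a))\zeta,\sigma(\varphi(a'))\zeta\rangle
    \approx\langle\pi(a)\xi,\pi(a')\xi\rangle .
  \end{equation}
  For each unit vector $\eta\in H_n$ choose $a_\eta\in A_n$ of norm at
  most $2$ with $\pi(a_\eta)\xi=\eta$.  Let
  $v(\eta)=\sigma(\varphi(a_\eta))\zeta$, and extend $v$ by positive
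  homogeneity.  By \eqref{e.inner}, $v$ nearly preserves inner products,
  and $\sigma(\varphi(c))\zeta\approx v(\pi(c)\xi)$ for bounded
  $c\in A_n$.  Taking $c=aa_\eta$ gives
  $\sigma(\varphi(a))v(\eta)\approx v(\pi(a)\eta)$ for bounded
  $a\in A_n$ and unit vectors $\eta$.  By transitivity,
  Lemma~\ref{L.linear} applies to $v$ with $\delta\to0$ as
  $n\to\infty$, and it gives the required $u$.
\end{proof}

We fix the error sequence provided by this lemma, and call a pair
$(\sigma,u)$ that satisfies its conclusion an \emph{$n$-partner} of
$\pi$.

\begin{lemma}
  \label{L.coherent}
  Let $n$ be large, and let $(\sigma,u)$ be an $n$-partner of $\pi$.
  \begin{enumerate}
  \item $\sigma(\varphi(a))\approx u\pi(a)u^*$ for all contractions
    $a\in A_n$.
  \item If $m\geq n$ and $(\sigma',u')$ is an $m$-partner of $\pi$,
    then there is a unitary $w$ with $w\sigma'(\cdot)w^*=\sigma$ and
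    $wu'\approx u|_{H_m}$.  The error does not depend on $m$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  In (1) put $m=n$.  In both parts, fix a unit vector $\xi\in H_m$ and a
  positive contraction $g\in A_m$ with $\pi(g)\xi\approx\xi$.  Let
  $\zeta=u\xi/\norm{u\xi}$, so that
  $\sigma(\varphi(g))\zeta\approx\zeta$.

  (1) Every unit vector of $K_\sigma$ is $\sigma(b)\zeta$ for a bounded
  $b\in B$.  By Lemma~\ref{L.uniform}(2) there is a bounded $c\in A_n$
  with
  \[
  \sigma(\varphi(a))\sigma(b)\zeta\approx
  \sigma(\varphi(a)b\varphi(g))\zeta\approx
  \sigma(\varphi(c))\zeta\approx u\pi(c)\xi .
  \]
  Thus $(1-uu^*)\sigma(\varphi(a))\approx0$.  Replacing $a$ by $a^*$ and
  taking adjoints, we get
  $\sigma(\varphi(a))\approx\sigma(\varphi(a))uu^*\approx u\pi(a)u^*$.

  (2) Let $\zeta'=u'\xi/\norm{u'\xi}$.  For a contraction $b\in B$
  choose a bounded $c\in A_m$ with
  $\varphi(g)b\varphi(g)\approx\varphi(c)$.  Then
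  \[
  \langle\sigma(b)\zeta,\zeta\rangle\approx\langle\pi(c)\xi,\xi\rangle
  \approx\langle\sigma'(b)\zeta',\zeta'\rangle .
  \]
  Pure states at distance less than $2$ are equivalent \cite{GK}, so
  some unitary $w$ intertwines $\sigma'$ and $\sigma$.  By
  irreducibility the distance between our two states is
  $2(1-|\langle\zeta,w\zeta'\rangle|^2)^{1/2}$.  After multiplying $w$
  by a scalar we therefore have $w\zeta'\approx\zeta$.  Every unit
  vector of $H_m$ is $\eta=\pi(a)\xi$ for a bounded $a\in A_m$, and
  \[
  u\eta\approx\sigma(\varphi(a))\zeta\approx
  w\sigma'(\varphi(a))\zeta'\approx wu'\eta .\qedhere
  \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spatial}]
  By Proposition~\ref{P.induced} and Theorem~\ref{thm:vignati}, we only
  have to show that a trivial $\Phi$ is spatial.  Passing to a
  subsequence of $(e_n)$, we may assume that the last two lemmas hold
  for all $n\geq0$ with errors at most $2^{-n-4}$.

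  Let $\pi$ be irreducible with $H_0\neq0$, and let $P_n$ be the
  projection onto $H_n$.  By Lemma~\ref{L.coherent}(2) we can choose
  $n$-partners $(\sigma,u_n)$ with a common $\sigma$ so that
  $\norm{u_{n+1}-u_nP_{n+1}}\leq2^{-n-4}$.  Here $u_n$ is extended by
  zero on $H_n^\perp$, and $u_n=0$ if $H_n=0$.  The operator
  \[
  U_\pi=u_0+\sum_n(u_{n+1}-u_nP_{n+1})
  \]
  satisfies $\norm{U_\pi}\leq2$, $U_\pi=U_\pi P_0$ and
  $\norm{U_\pi P_n-u_n}\leq2^{-n-3}$.  Hence, for contractions
  $a\in A_n$,
  \begin{equation}
    \label{e.Upi}
    \norm{P_nU_\pi^*U_\pi P_n-P_n}\leq2^{-n},\qquad
    U_\pi\pi(a)U_\pi^*\approx\sigma(\varphi(a)).
  \end{equation}
  When $H_n\neq0$, the second estimate comes from
  Lemma~\ref{L.coherent}(1).  When $H_n=0$, that lemma at level $0$
  gives $\norm{\sigma(\varphi(g))}\leq1/2$ for all contractions
  $g\in A_n$.  Choosing $g$ with $ga\approx a$, we get
  $\norm{\sigma(\varphi(a))}\leq\frac12\norm{\sigma(\varphi(a))}+\epsilon_n$,
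  which again gives the estimate.

  Let $H$ be the direct sum of one irreducible representation of $A$
  from each equivalence class.  Let $K$ be the direct sum of the
  partners of those with $H_0\neq0$, and let $U_0\colon H\to K$ be the
  direct sum of the $U_\pi$, extended by zero.  From now on $P_n$ is the
  support projection of $A_n$ in $H$.  The estimates \eqref{e.Upi} are
  uniform in $\pi$, so they hold for $U_0$.  Together with
  \eqref{e.inverse}, they show that the representation of $B$ on $K$ is
  asymptotically isometric on escaping sequences.  It is therefore
  faithful on some tail $B_m$, and its kernel is orthogonal to the ideal
  $I$ generated by $B_m$.  We add to $K$ a faithful nondegenerate
  representation of $B/I$.  Now $A$ and $B$ both act faithfully, and for
  escaping sequences
  \begin{equation}
    \label{e.U0}
    U_0a_kU_0^*-\varphi(a_k)\to0,\qquad U_0\psi(b_k)U_0^*-b_k\to0 .
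  \end{equation}

  The errors made at early levels may be spread out to infinity in $K$,
  and we must cut them off.  Fix $n$.  For an escaping sequence of
  contractions $b_k$ we have $\psi(b_k)(1-P_{n+1})\to0$, and so
  \eqref{e.U0} and \eqref{e.Upi} give
  \[
  \limsup_k\norm{b_kU_0(P_n-P_{n+1})}
  \leq2\norm{P_{n+1}U_0^*U_0(P_n-P_{n+1})}\leq2^{1-n}.
  \]
  So there is $m_n$ with
  $\norm{(1-f_{m_n})U_0(P_n-P_{n+1})}\leq2^{2-n}$.  Let
  \[
  U=U_0-\sum_n(1-f_{m_n})U_0(P_n-P_{n+1}).
  \]
  Then $\norm{(U-U_0)P_n}\to0$.  Hence \eqref{e.U0} holds for $U$, and
  $P_nU^*UP_n-P_n\to0$.  Moreover, for each $n$ there is $l$ with
  $U(1-P_n)=f_lU(1-P_n)$.

  Let $(a_k)$ escape.  By \eqref{e.U0} applied to $a_ka_k^*$, we have
  $f_lUa_k\to0$ for every $l$.  Thus $(1-P_n)U^*Ua_k\to0$ for every $n$.
  Since also $(1-P_n)a_k\to0$, we get
  \[
  \limsup_k\norm{(U^*U-1)a_k}\leq\norm{P_nU^*UP_n-P_n}\sup_k\norm{a_k}.
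  \]
  Letting $n\to\infty$ shows that $U^*U-1$ is negligible.  Together with
  \eqref{e.U0}, this gives
  \[
  Ua_k-\varphi(a_k)U\to0,\qquad b_kU-U\psi(b_k)\to0,\qquad
  (UU^*-1)b_k\to0,
  \]
  and $U^*b_kU-\psi(b_k)\to0$.  Therefore $U$ is a conjugacy at
  infinity.

  Finally, let $(x,y)\in\Gamma_\Phi$, let $(b_k)$ escape, and put
  $a_k=\psi(b_k)$.  Up to terms tending to $0$,
  \[
  (UxU^*-y)b_k=Uxa_kU^*-y\varphi(a_k)=\varphi(xa_k)-y\varphi(a_k),
  \]
  and this tends to $0$ by \eqref{e.inverse}.  The same applies to
  $(x^*,y^*)$.  So $UxU^*-y$ is negligible, and $U$ induces $\Phi$.
\end{proof}

\section{The main result}
\label{S.Main}

We now turn a conjugacy at infinity into a Fredholm equivalence.
Following Christensen \cite{Ch:near}, say that a C*-algebra $D$ has the
\emph{distance property} with constant $\kappa$ if
\[
\dist(Y,\rho(D)')\leq\kappa\sup\{\norm{[Y,\rho(d)]}:d\in D,\ \norm d\leq1\}
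\]
for every representation $\rho$ of $D$, possibly degenerate, and every
operator $Y$ on its space.  We impose the following conditions.

\begin{hypothesis}
  \label{hyp}
  The algebra $A$ is separable, and
  \begin{itemize}
  \item $A$ has no nonzero unital quotient;
  \item the hereditary subalgebras of $A$ have the distance property
    with a common constant $\kappa$.
  \end{itemize}
\end{hypothesis}

We shall see in Section~\ref{S.Algebras} that the second condition
always holds.

\begin{theorem}
  \label{thm:fredholm}
  If $A$ and $B$ satisfy Hypothesis~\ref{hyp}, then every trivial
  isomorphism from $Q(A)$ onto $Q(B)$ is induced by a Fredholm
  equivalence.
\end{theorem}

The proof takes four lemmas.  The first is essentially due to
Christensen \cite{Ch:near}, and we include the argument for the
non-unital case.

\begin{lemma}
  \label{L.cb}
  Let $D$ and $E$ be C*-algebras on the same Hilbert space.  Suppose
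  that $D$ has the distance property with constant $\kappa$, and that
  every contraction in $D$ is within $\delta$ of $E$.  Then for all $k$
  every contraction $x\in M_k(D)$ is within $(2\kappa+1)\delta$ of
  $M_k(E)$.
\end{lemma}

\begin{proof}
  By the Hahn--Banach theorem there are a representation $\rho$ of
  $C^*(D,E)$ on a space $L$ and unit vectors $\xi,\eta\in L^k$ such that
  the functional $\langle\rho(\cdot)\xi,\eta\rangle$ vanishes on
  $M_k(E)$ and takes the value $\dist(x,M_k(E))$ at $x$.  Let $p$ be the
  support projection of $\rho(E)$, and let $q$ be the projection onto
  the closed span of the sets $\rho(E)\xi_j$.  We let $p$ and $q$ act
  diagonally on $L^k$.  Then $q\xi=p\xi$, $q\eta=0$, and $q$ commutes
  with $\rho(E)$.

  For contractions $d\in D$ we have $\norm{[q,\rho(d)]}\leq\delta$ and
  $\norm{\rho(d)(1-p)}\leq\delta$.  The first inequality and the
  distance property give $\norm{[q,\rho(x)]}\leq2\kappa\delta$.  The
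  second, applied to an approximate unit of $D$, gives
  $\norm{\rho(x)(1-p)}\leq\delta$.  It remains to note that
  \[
  \langle\rho(x)\xi,\eta\rangle
  =\langle[\rho(x),q]\xi,\eta\rangle+\langle\rho(x)(1-p)\xi,\eta\rangle .
  \qedhere
  \]
\end{proof}

By Theorem~\ref{thm:spatial}, our isomorphism is induced by a conjugacy
at infinity $U\colon H\to K$.  Let $\tilde U=U\otimes1$, acting from
$H\otimes\ell_2$ to $K\otimes\ell_2$.  We regard $\cK\otimes A$ and
$\cK\otimes B$ as algebras of matrices on these spaces.  Let $P_n$ again
be the support projection of $A_n$.  Since $U^*U-1$ is negligible, $UP_n$
is within $o(1)$ of a partial isometry $U_n$ with initial projection
$P_n$.  Every contraction in the C*-algebra $U_nA_nU_n^*\cong A_n$ is
within $o(1)$ of $B$, so Lemma~\ref{L.cb} applies.  The same holds with
$A$ and $B$ exchanged.  After passing to subsequences of $(e_n)$ and
$(f_n)$, we therefore have, with $\delta_n=2^{-n-10}$,
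\begin{equation}
  \label{e.cb}
  \begin{gathered}
    \norm{(U^*U-1)P_n}<\delta_n,\\
    \dist(\tilde Ux\tilde U^*,\cK\otimes B)<\delta_n,\qquad
    \dist(\tilde U^*y\tilde U,\cK\otimes A)<\delta_n
  \end{gathered}
\end{equation}
for all contractions $x\in\cK\otimes A_n$ and $y\in\cK\otimes B_n$.  By
compressing, we may approximate a row by a row, and a finite rectangular
matrix by one of the same shape.

Next we embed all of $A$ into matrices over each tail, as in Brown's
stabilization theorem \cite{Br:stable}.  Let $d_0=e_0$ and
$d_j=e_j-e_{j-1}$ for $j\geq1$.  Then $d_jd_l=0$ when
$\abs{j-l}\geq2$.

\begin{lemma}
  \label{L.columns}
  For every $n$ there are elements $v_{n,i}\in\overline{A_nA}$, for
  $i\in\NN$, and a partition of $\NN$ into finite intervals $I_{n,j}$
  such that $\sum_{i\in I_{n,j}}v_{n,i}^*v_{n,i}=d_j$ for all $j$.
\end{lemma}

\begin{proof}
  If an ideal contains $A_n$, then $e_{n+1}$ is a unit modulo that
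  ideal.  So by Hypothesis~\ref{hyp} the tail $A_n$ is full.  Hence
  $e_{j+1}$ is at distance less than $1/2$ from a finite sum
  $\sum w_i^*w_i$ with $w_i\in\overline{A_nA}$.  By
  \cite[Lemma~2.2]{KR}, if $a,b$ are positive and
  $\norm{a-b}<\epsilon$, then $(a-\epsilon)_+=c^*bc$ for some $c$.  So
  we may assume that the sum equals $(e_{j+1}-1/2)_+$.  Since
  $e_{j+1}d_j=d_j$, the elements $\sqrt2\,w_id_j^{1/2}$ serve for the
  interval $I_{n,j}$.
\end{proof}

Let $V_n\colon H\to H\otimes\ell_2$ be the column with entries
$v_{n,i}$.  Only finitely many entries of $V_ne_l$ are nonzero, and
$v_{m,i}v_{n,i'}^*=0$ if $i\in I_{m,j}$, $i'\in I_{n,l}$ and
$\abs{j-l}\geq2$.  This gives the following properties.
\begin{itemize}
\item $V_n$ is an isometry, and $V_n=(P_n\otimes1)V_n$.
\item $V_nAV_n^*\subset\cK\otimes A_n$ and
  $V_n^*(\cK\otimes A)V_n\subset A$.
\item If $a\in A_n$, then $aV_n^*$ is a row in $\cK\otimes A_n$.
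\item If $m\geq n$, then $V_mV_n^*$ is a block tridiagonal matrix over
  $A_n$, with finite rectangular blocks.
\end{itemize}

Let $R_n=\tilde UV_n$, and let $\cM=M(\cK\otimes B)$, acting on
$K\otimes\ell_2$.  Conjugation by $R_n$ carries all of $A$ approximately
into $\cK\otimes B$.  The key point is that the $R_n$ converge once they
are corrected by elements of $\cM$.

\begin{lemma}
  \label{L.Cauchy}
  There are an isometry $S\colon H\to K\otimes\ell_2$ and partial
  isometries $z_n\in\cM$ such that $SS^*\in\cM$ and
  $\norm{S-z_n^*R_n}=O(2^{-n})$.
\end{lemma}

\begin{proof}
  By \eqref{e.cb}, $\norm{R_n^*R_n-1}<\delta_n$.  For $m\geq n$, each
  nonzero block of $R_mR_n^*=\tilde UV_mV_n^*\tilde U^*$ is within
  $\delta_n$ of a matrix over $B$ of the same shape.  Making these
  replacements on each of the three block diagonals moves $R_mR_n^*$ by
  at most $3\delta_n$.  The result is a bounded matrix over $B$ with
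  finitely many nonzero entries in each row and column, so it lies in
  $\cM$.  Thus
  \[
  \dist(R_mR_n^*,\cM)\leq3\delta_n\qquad(m\geq n).
  \]

  Functional calculus now gives projections $p_n\in\cM$ with
  $\norm{p_n-R_nR_n^*}=O(\delta_n)$.  Choose $y_n\in\cM$ within
  $3\delta_n$ of $R_{n+1}R_n^*$.  Then $p_{n+1}y_np_n$ is invertible as
  a map from the range of $p_n$ to that of $p_{n+1}$.  Its polar part
  $w_n$ lies in $\cM$ and satisfies
  \[
  w_n^*w_n=p_n,\qquad w_nw_n^*=p_{n+1},\qquad
  \norm{w_n-R_{n+1}R_n^*}=O(\delta_n).
  \]
  Let $z_0=p_0$ and $z_{n+1}=w_nz_n$, so that $z_n^*z_n=p_0$ and
  $z_nz_n^*=p_n$.  Then
  \[
  \norm{z_{n+1}^*R_{n+1}-z_n^*R_n}\leq\norm{w_n^*R_{n+1}-R_n}=O(\delta_n).
  \]
  So $z_n^*R_n$ converges in norm to an operator $S$.  We have
  $S^*S=\lim R_n^*p_nR_n=1$ and $SS^*=\lim z_n^*R_nR_n^*z_n=p_0$.
\end{proof}

\begin{lemma}
  \label{L.exact}
  We have $SAS^*\subset\cK\otimes B$ and $S^*(\cK\otimes B)S=A$.
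\end{lemma}

\begin{proof}
  For a contraction $a\in A$, the operator $SaS^*$ is the limit of
  $z_n^*\tilde U(V_naV_n^*)\tilde U^*z_n$.  By \eqref{e.cb} the $n$th
  term is within $\delta_n$ of $\cK\otimes B$.  This proves the first
  assertion, and also that $A\subset S^*(\cK\otimes B)S$.

  Conversely, let $y\in\cK\otimes B$ be a contraction.  Then
  $S^*yS=\lim R_n^*y_nR_n$, where $y_n=z_nyz_n^*\in\cK\otimes B$.  Fix
  $m$.  Since $f_{m+1}U$ is negligible, we have
  $\norm{f_{m+1}UP_n}\to0$.  So the limit is unchanged if we replace
  $y_n$ by its compression $y_n'$ with $(1-f_{m+1})\otimes1$ on both
  sides.  Now $y_n'\in\cK\otimes B_m$, and hence
  \[
  R_n^*y_n'R_n=V_n^*(\tilde U^*y_n'\tilde U)V_n
  \]
  is within $\delta_m$ of $A$.  As $m$ was arbitrary, $S^*yS\in A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fredholm}]
  Let $\cR$ be the space of rows in $\cK\otimes B$, regarded as
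  operators from $K\otimes\ell_2$ to $K$.  Then $\cR\cM\subset\cR$.  Let
  \[
  X=\cR S\subset\cB(H,K).
  \]
  This is a closed subspace, being the isometric image of $\cR SS^*$.
  By Lemma~\ref{L.exact} we have $BX\subset X$, $XA\subset X$ and
  $XX^*\subset B$, and $X^*X$ spans a dense subspace of $A$.  In
  particular $BXA$ spans a dense subspace of $X$, so the elements of $X$
  are negligible.

  We now perturb $U$ to a multiplier of $X$.  For a contraction
  $a\in A_n$, Lemma~\ref{L.Cauchy} gives
  \[
  Ua=UaS^*S=U(aV_n^*)\tilde U^*z_nS+O(2^{-n}).
  \]
  By \eqref{e.cb} the row $U(aV_n^*)\tilde U^*$ is within $\delta_n$ of
  $\cR$.  Hence $\dist(Ua,X)=O(2^{-n})$.  Since $d_j\in A_{j-2}$ for
  $j\geq2$, we can choose $x_j\in X$ with
  $\sum_j\norm{Ud_j-x_j}<\infty$.  Let
  \[
  T=U-\sum_j(Ud_j-x_j).
  \]
  Then $U-T$ is negligible.  For $a\in A$ and $b\in B$ we have
  $Ua=\sum_jUd_ja$ and $bU=\sum_jbUd_j$ in norm, the latter because $bU$
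  is negligible.  Thus $Ta=\sum_jx_ja$ and $bT=\sum_jbx_j$ belong to
  $X$.  So $T$ is a multiplier of $X$, and therefore
  \[
  T^*T\in M(A),\qquad TM(A)T^*\subset M(B).
  \]

  The multipliers $1-T^*T$ and $1-TT^*$ are negligible, so they lie in
  $A$ and $B$, respectively.  Likewise, if $(x,y)\in\Gamma_\Phi$, then
  $TxT^*-y$ is negligible and so lies in $B$.  Hence $T$ induces $\Phi$.

  It remains to see that $X$ is full over $B$.  Let $I$ be the closed
  span of $XX^*$.  For every $b\in B$ we have $bTT^*\in I$, so the
  element $1-TT^*$ of $B$ is a unit modulo the ideal $I$.  By
  Hypothesis~\ref{hyp}, $I=B$.
\end{proof}

\section{A more precise result}
\label{S.Unique}

In this section we show that the bimodule just constructed is an
invariant of the isomorphism.

\begin{theorem}
  \label{thm:pic}
  Suppose that $A$ satisfies Hypothesis~\ref{hyp}.  Assign to a trivial
  automorphism of $Q(A)$ the class of $X$, where $(X,T)$ is any Fredholm
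  equivalence inducing it.  This defines a homomorphism into $\Pic(A)$.
  Its kernel is the group of inner automorphisms, and its range consists
  of all bimodules that occur in Fredholm equivalences.
\end{theorem}

\begin{proof}
  In a faithful nondegenerate representation of the linking algebra of
  $X$, the multiplier $T$ is a conjugacy at infinity.  So every Fredholm
  equivalence induces a trivial isomorphism.  Fredholm equivalences can
  be composed by taking tensor products and inverted by taking adjoints,
  and those with $X=A$ induce exactly the inner automorphisms.  By
  Theorem~\ref{thm:fredholm}, it therefore suffices to show that
  $X\cong A$ whenever $(X,T)$ induces the identity.

  Represent the linking algebra $L$ of $X$ so that
  $X\subset\cB(H_1,H_2)$, with $A$ acting on the two spaces by $\pi_1$
  and $\pi_2$.  Our assumption implies that
  \[
  \Delta(x)=T\pi_1(x)-\pi_2(x)T\in X\qquad\text{for all }x\in M(A).
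  \]
  If $(a_k)$ escapes in $A$, then $(\Delta(a_k))$ escapes in $L$.  On a
  set $R$ given by Lemma~\ref{L.sparse} for both sequences, the sum
  $\sum_R\Delta(a_k)=\Delta(\sum_Ra_k)$ lies in $L$, and so
  $\Delta(a_k)\to0$ along $R$.  It follows that the norm $\gamma_n$ of
  $\Delta$ on $A_n$ tends to $0$.  Apply the distance property to
  $\pi_1\oplus\pi_2$ on $A_n$, and take the off-diagonal corner.  This
  gives $T_n\colon H_1\to H_2$ that intertwines $\pi_1$ and $\pi_2$ on
  $A_n$ and satisfies $\norm{T-T_n}\leq\kappa\gamma_n$.

  Using the columns from Lemma~\ref{L.columns}, define
  \[
  W_n=\pi_2(V_n)^*(T\otimes1)\pi_1(V_n),\qquad
  W_n'=\pi_2(V_n)^*(T_n\otimes1)\pi_1(V_n).
  \]
  Each $W_n$ is a multiplier of $X$.  The operator $T_n\otimes1$
  intertwines all bounded matrices over $A_n$.  Applying this to
  $V_naV_n^*$ shows that $W_n'\pi_1(a)=\pi_2(a)W_n'$ for every $a\in A$.
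  Applying it to $V_mV_n^*$ shows that
  \[
  W_n'=\pi_2(V_m)^*(T_n\otimes1)\pi_1(V_m)\qquad(m\geq n).
  \]
  Hence $\norm{W_m-W_n'}\leq\kappa\gamma_n$ for $m\geq n$.  So $W_n$ and
  $W_n'$ converge in norm to a multiplier $W$ of $X$ that intertwines
  $\pi_1$ and $\pi_2$.

  Finally, applying the intertwining property to $V_nV_n^*$ gives
  \[
  W_n'^*W_n'=\pi_1(V_n)^*(T_n^*T_n\otimes1)\pi_1(V_n).
  \]
  This tends to $1$, because $1-T^*T\in\pi_1(A)$ and the entries of
  $V_n$ lie in $\overline{A_nA}$.  Thus $W^*W=1$, and similarly
  $WW^*=1$.  So $a\mapsto W\pi_1(a)$ is an isomorphism of bimodules from
  $A$ onto $X$.
\end{proof}

\section{Algebras satisfying the hypothesis}
\label{S.Algebras}

We now verify Hypothesis~\ref{hyp} and complete the proof of
Theorem~\ref{thm:main}.  The first condition clearly holds for simple
non-unital algebras, and it passes to tensor products.

\begin{proposition}
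  If $A$ has no nonzero unital quotient and $C$ is separable, then
  $A\otimes C$ has no nonzero unital quotient, for any C*-tensor norm.
\end{proposition}

\begin{proof}
  Otherwise, represent a unital quotient nondegenerately.  This gives
  commuting representations $\pi$ of $A$ and $\rho$ of $C$ such that
  $\pi(e_n)\rho(c_n)\to1$ in norm, where $(c_n)$ is an approximate unit
  of $C$.  Since $\pi(e_n)\rho(c_n)\leq\pi(e_n)\leq1$, the algebra
  $\pi(A)$ is unital.
\end{proof}

For nuclear algebras the second condition is classical
\cite{Ch:pert}.

\begin{proposition}
  The hereditary subalgebras of a nuclear C*-algebra have the distance
  property with constant $2$.
\end{proposition}

\begin{proof}
  Such a subalgebra $D$ is nuclear, so $\rho(D)''$ is injective and has
  Schwartz's property~P.  That is, the weakly closed convex hull of the
  operators $uYu^*$, for unitaries $u\in\rho(D)''$, meets $\rho(D)'$.
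  Each $u$ is a scalar plus an element of norm at most $2$ in the strong
  closure of $\rho(D)$.  Now apply Kaplansky's density theorem.
\end{proof}

For general algebras we use the following result, obtained as part of
the solution of Kadison's similarity problem.

\begin{theorem}[\cite{OA:sim}]
  \label{thm:sim}
  There is a universal constant $\kappa$ such that for every unital von
  Neumann algebra $N\subset\cB(L)$ and every $Y\in\cB(L)$,
  \[
  \dist(Y,N)\leq\kappa\sup\{\norm{(1-p)Yp}:p\text{ is a projection in }N'\}.
  \]
\end{theorem}

\begin{proposition}
  \label{P.all}
  Every C*-algebra has the distance property with the constant $\kappa$
  of Theorem~\ref{thm:sim}.
\end{proposition}

\begin{proof}
  Take $N=\rho(D)'$.  If $p\in N'$ is a projection, then $p$ or $1-p$
  lies in the strong closure of $\rho(D)$.  By Kaplansky's density
  theorem,
  \[
  \norm{(1-p)Yp}\leq\norm{[Y,p]}\leq\sup_{\norm d\leq1}\norm{[Y,\rho(d)]}.
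  \qedhere
  \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:out}]
  By Proposition~\ref{P.all} the algebras satisfy Hypothesis~\ref{hyp},
  and by Theorem~\ref{thm:vignati} all isomorphisms between their
  coronas are trivial.  Apply Theorems~\ref{thm:fredholm}
  and~\ref{thm:pic}.  Stable isomorphism follows from \cite{BGR}.
\end{proof}

\section{Algebraically trivial isomorphisms}
\label{S.Trivial}

We close by comparing Fredholm equivalences with the notion proposed in
\cite{Vi}.  There an isomorphism is called \emph{algebraically trivial}
if it is induced by an isomorphism from $\overline{aM(A)a}$ onto
$\overline{bM(B)b}$ that carries $\overline{aAa}$ onto $\overline{bBb}$,
where $a$ and $b$ are positive multipliers with $1-a\in A$ and
$1-b\in B$.

\begin{proposition}
  Suppose that $\Phi$ is induced by a Fredholm equivalence $(X,T)$.
  Then $\Phi$ is algebraically trivial.  If $A$ has an approximate unit
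  of projections, then $\Phi$ is induced by an isomorphism from
  $(1-p)A(1-p)$ onto $(1-q)B(1-q)$ for some projections $p\in A$ and
  $q\in B$.
\end{proposition}

\begin{proof}
  Represent the linking algebra faithfully, and let $T=va$ be the polar
  decomposition.  Put $b=\abs{T^*}$.  Then $1-a\in A$ and $1-b\in B$.
  We have $v(axa)v^*=TxT^*$ for $x\in M(A)$, and $v^*(byb)v=T^*yT$ for
  $y\in M(B)$.  So conjugation by $v$ is the required isomorphism.

  For the second assertion, choose a projection $p\in A$ with
  $\norm{(1-p)(1-T^*T)(1-p)}<1$.  The polar part $T'$ of $T(1-p)$ is a
  multiplier of $X$ with $T'^*T'=1-p$ and $T'-T\in X$.  Hence
  $q=1-T'T'^*$ is a projection in $B$, and conjugation by $T'$ is as
  required.
\end{proof}

Thus Vignati's conjecture, that forcing axioms make all isomorphisms
algebraically trivial, holds for all separable algebras without unital
quotients.  This restriction cannot be dropped.  In \cite{AFT} it is
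shown in ZFC that $\ell_\infty(C)/c_0(C)$ has an automorphism which is
not algebraically trivial, where $C$ is the unitization of
$C([0,1],\cK)$.  The authors of \cite{AFT} conclude that the definition
should be revised, and Theorem~\ref{thm:spatial} supplies a revision
that is valid for all separable algebras.

By Theorem~\ref{thm:main}, no counterexample to the corrected form of
Sakai's question can be constructed in ZFC.  For direct sums of unital
algebras, the Continuum Hypothesis does produce isomorphic coronas with
no trivial isomorphism between them \cite{Gh,AFT}.  Those examples use
countable saturation and have many unital quotients.  We have not been
able to settle the simple case.

\begin{question}
  Is it a theorem of ZFC that separable, simple, non-unital C*-algebras
  with isomorphic coronas are stably isomorphic?
\end{question}

\end{document}
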